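# Symplectic cohomology can be finite-dimensional and nonzero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Weinstein manifolds whose rational symplectic cohomology has dimension 16, and which contain a Lagrangian disc with one-dimensional wrapped Floer cohomology. This answers the folk "zero or infinite" questions for both theories negatively in characteristic zero. More generally, up to a finite-dimensional error, the Hochschild homology of any finite cell dg algebra is the symplectic cohomology of a Weinstein manifold. It follows that Seidel's growth rate takes every non-negative rational value.

## 1. Introduction

All coefficients are rational, and all Weinstein manifolds have finite type. The results extend to any field of characteristic zero by base change.

Let $X$ be a Liouville manifold and $H$ a Hamiltonian of slope one at infinity. The *growth function* of $X$ is
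$$\gamma_X(t)=\dim\operatorname{im}\big(HF^*(tH)\to SH^*(X)\big).$$
Write $\gamma\sim\gamma'$ if $\gamma(t)\le C\gamma'(Ct+C)+C$ for some $C$, and vice versa. The class of $\gamma_X$ is an invariant of $X$, and so is Seidel's *growth rate* $\limsup \log\gamma_X(t)/\log t$ [Se].

Growth is at most polynomial for affine varieties [Se, Mc]. Côté and Kartal [CK] gave a categorical description of growth. They deduced that it is at most exponential for Weinstein manifolds, and polynomial of integer degree for mirrors of complements of ample divisors. Whether $\gamma_X$ can be bounded without being zero is an old problem.

> **Folk questions** ([G1, §1]; see also [CHK]). Must the symplectic cohomology of a Liouville manifold of positive dimension be zero or infinite-dimensional? Must the same hold for $HW^*(L,L)$, when $L$ is a connected non-compact exact Lagrangian?

The strongest general result I know points towards a positive answer. Ganatra [G1] proved that the wrapped Fukaya category $\mathcal W(X)$ of a Weinstein manifold is zero or non-proper, and that each such $L$ is zero or a non-proper object. Finite-dimensional examples were known when exactness is dropped [Ri].

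We show that both answers are negative.

**Theorem A.** *For every sufficiently large $n$ there is an $(n-2)$-connected Weinstein manifold $X$ of dimension $2n$ with*
$$\sum_j \dim SH^j(X)\,t^j=(1+t)^3+2t^{\,n-6}(1+t)^2 .$$
*Moreover, $X$ has a Lagrangian cocore $L\cong\mathbb R^n$ with $HW^*(L,L)=\mathbb Q$.*

Since $X$ is 2-connected, its grading and orientation data are unique, and no twisted coefficients are involved. The map $H^*(L)\to HW^*(L,L)$ is an isomorphism, exactly as if $\partial_\infty L$ had no Reeb chords.

Call a dg algebra *finite cell* if it is quasi-isomorphic to a free algebra $\mathbb Q\langle b_1,\dots,b_r\rangle$ with $db_i\in\mathbb Q\langle b_1,\dots,b_{i-1}\rangle$. The generators may have any integer degrees.

**Theorem B.** *Let $B\neq0$ be a finite cell dg algebra. For every sufficiently large $n$ there are a Weinstein manifold $X^{2n}$ and a cocore $L$ with $CW^*(L,L)\simeq B$, such that the open-closed map $HH_*(B)\to SH^{n-*}(X)$ has finite-dimensional kernel and cokernel.*

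**Theorem C.** *For $\Phi\in\mathbb Z[a_1,\dots,a_r]$, put*
$$\nu_\Phi(t)=\#\{a\in\mathbb N^r:\Phi(a)=0,\ |a|\le t\},\qquad |a|=a_1+\dots+a_r .$$
*There is a Weinstein manifold with $\gamma_X\sim\nu_\Phi$. In particular, $\log t$ and $t^\alpha$, for every rational $\alpha\geq 0$, occur as growth functions.*

I know of no earlier example with non-integer growth rate.

The geometric input is a realization theorem for Keller's Calabi–Yau completions $\Pi_n(A)$ [K1]. These were known to arise from certain Milnor fibres and plumbings [LU, Li, KL].

**Theorem D.** *Let $A$ be a finite cell dg algebra and $E\ne0$ a finite cell $A$-module. For every sufficiently large $n$ there is a Weinstein manifold $X^{2n}$ with $\operatorname{Perf}\mathcal W(X)\simeq\operatorname{Perf}\Pi_n(A)$, in which $\Pi_n(A)\otimes_AE$ is represented by a cocore. It is obtained by deleting cocores from the affine Fermat quartic $\{z_1^4+\dots+z_{n+1}^4=1\}$.*

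Section 3 constructs an algebra whose Calabi–Yau completions have finite-dimensional Hochschild homology. Sections 4 and 5 prove Theorem D, and Sections 6 and 7 deduce the other theorems.

Several ideas are borrowed. Localizing a Fukaya category by deleting handles follows Lazarev–Sylvan [LS]. Proposition 4.2 is a combinatorial form of Efimov's description of finite cell categories as quotients of directed ones [Ef]. Lemma 2.1(c) is Mather's mapping torus trick. Encoding Diophantine equations in graded algebras goes back to Anick [An].

Our method needs characteristic zero and large dimension, and we do not settle the questions over finite fields. Nor do we disprove Viterbo's algebraic Weinstein conjecture: in Theorem A, the map $H^*(X)\to SH^*(X)$ is not an isomorphism.

## 2. Algebraic preliminaries

Complexes are cohomologically graded. Categories of modules are derived $\infty$-categories, and all Homs, tensor products and colimits are derived. Modules are left modules. We write $\mathcal D=\operatorname{Mod}\mathbb Q$, and $CC_*$, $CC^*$ for Hochschild complexes.

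A module is *finite cell* if it is a finite iterated cone of shifts of the free module. A finite cell algebra $C$ is a finite cell bimodule over itself, because the kernel of $C\otimes C\to C$ is semifree on the generators. In particular, $C$ is smooth.

**Lemma 2.1.** *Let $B$ and $C$ be finite cell algebras.*

*(a) The tensor algebra $T_C(N)$ of a finite cell bimodule is finite cell. So is the derived localization of $C$ at a matrix of degree-zero cocycles.*

*(b) $C\otimes B$ is finite cell.*

*(c) If $R$ is a homotopy retract of $C$ and $\sigma$ is an automorphism of $R$, then $R\rtimes_\sigma\mathbb Z$ is finite cell.*

*Proof.* (a) For $T_C(N)$, adjoin one generator for each cell of $N$. For the localization, adjoin a left inverse, a right inverse, and the two homotopies.

(b) Induct on the generators of $C$. Adjoining a generator with differential $z$ changes $C\otimes B$ by a pushout along $\mathbb Q\langle z\rangle\otimes B\to B$. This map is modelled by $T_B(N)\to T_B(\operatorname{cone}\mathrm{id}_N)$, where $N$ is a finite semifree resolution of a shift of the diagonal bimodule. So it adjoins finitely many generators.

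(c) Choose $i:R\to C$ and $r:C\to R$ with $ri\simeq\mathrm{id}$, and put $f=i\sigma r$. The bimodule $N$ representing extension of scalars along $f$ is finite cell, since it is induced on one side from the diagonal. A $T_C(N)$-module is a $C$-module $M$ with a map $M\to f^*M$, given by multiplication by $1\in N$. Inverting this element gives a finite cell algebra $C'$.

Write $\operatorname{Fix}(\Psi)$ for the category of pairs $(M,\,M\xrightarrow{\sim}\Psi M)$. Then $\operatorname{Fix}(\Psi_1\Psi_2)\simeq\operatorname{Fix}(\Psi_2\Psi_1)$, since both classify objects $M,M'$ with isomorphisms $M'\simeq\Psi_2M$ and $M\simeq\Psi_1M'$. Hence
$$\operatorname{Mod}C'=\operatorname{Fix}(r^*\sigma^*i^*)\simeq\operatorname{Fix}(\sigma^*i^*r^*)\simeq\operatorname{Fix}(\sigma^*)=\operatorname{Mod}(R\rtimes_\sigma\mathbb Z).$$
These equivalences commute with the forgetful functors to $\mathcal D$, so the two algebras are quasi-isomorphic. ∎

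**Calabi–Yau completions.** For a smooth algebra $C$, put $C^!=\operatorname{Hom}_{C^e}(C,C^e)$. Then
$$CC_*(C,C^!\otimes_CN)\simeq CC^*(C,N).\tag{1}$$
Define $\Pi_n(C)=T_C(\theta)$, where $\theta=C^![n-1]$. A $\Pi_n(C)$-module is a $C$-module $M$ with a map $\theta\otimes_CM\to M$. The category of such modules depends only on $\mathcal A=\operatorname{Mod}C$ [K1], and we denote it by $\Pi_n(\mathcal A)$. For perfect $M$, the free objects satisfy
$$\operatorname{Hom}_{\Pi_n(C)}(\Pi_n(C)\otimes_CM,\ \Pi_n(C)\otimes_CM')=\bigoplus_{k\ge0}\operatorname{Hom}_C(M,\theta^{\otimes k}\otimes_CM').\tag{2}$$

Any tensor algebra $T=T_C(N)$ has a bimodule triangle $T\otimes_CN\otimes_CT\to T\otimes_CT\to T$. It gives the standard formula
$$CC_*(T)\simeq CC_*(C)\oplus\bigoplus_{k\ge1}\operatorname{cone}\big(1-\tau:\ CC_*(C,N^{\otimes k})\to CC_*(C,N^{\otimes k})\big).\tag{3}$$
Here $\tau$ rotates the $k$ factors, so $\tau=1$ when $k=1$.

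**Localization.** Let $Q$ be a perfect module over a smooth algebra $C$, and put $Q^\perp=\{M:\operatorname{Hom}(Q,M)=0\}$. Then $Q^\perp=\operatorname{Mod}C'$ for an algebra map $C\to C'$ with $C'\otimes_CC'\simeq C'$. The functor $\operatorname{Perf}C/\langle Q\rangle\to\operatorname{Perf}C'$ is fully faithful, and is an equivalence up to direct summands [NR].

The diagonal of $C'$ is induced from that of $C$. So $C'$ is smooth and $C'^!\simeq C'\otimes_CC^!\otimes_CC'$. Consequently
$$\Pi_n(Q^\perp)=\{M\in\operatorname{Mod}\Pi_n(C): M|_C\in Q^\perp\}=(\Pi_n(C)\otimes_CQ)^\perp.\tag{4}$$

## 3. An algebra with small Calabi–Yau completions

We use one elementary fact repeatedly.

$(*)$ *Let $\Bbbk$ have characteristic zero, and let $\mathbb Z$ act on $\Bbbk[y]$ by $p(y)\mapsto\mu\,p(y+1)$. If $\mu=1$, then $H^*(\mathbb Z;\Bbbk[y])$ is $\Bbbk$, in degree zero. Otherwise it vanishes.*

We will let a group act on affine space so that translations make all cohomology finite-dimensional, while the volume form is rescaled by a character of infinite order.

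Let $K=\mathbb Q(\sqrt5)$, $u=(3+\sqrt5)/2$ and $\mathcal O=\mathbb Z\oplus\mathbb Zu$. A bar denotes Galois conjugation, so $\bar u=u^{-1}$. Regard $R=K[x,y,z]$ as a $\mathbb Q$-algebra, and define automorphisms
$$\begin{aligned}
\tau_b&:(x,y,z)\mapsto(x+b,\ y,\ z) &&(b\in\mathcal O),\\
s&:(x,y,z)\mapsto(ux,\ y+1,\ z),\\
c&:(x,y,z)\mapsto(x,\ -y,\ z+1).
\end{aligned}$$
Here $\tau_b$ and $s$ fix $K$, while $c$ acts on $K$ by conjugation. One checks that
$$s\tau_bs^{-1}=\tau_{b/u},\qquad c\tau_bc^{-1}=\tau_{\bar b},\qquad csc^{-1}=s^{-1}.$$
These automorphisms generate $\Gamma=(\mathcal O\rtimes\langle s\rangle)\rtimes\langle c\rangle$, the fundamental group of a closed aspherical 4-manifold. This manifold is orientable: $u$ has norm one, and $c$ reverses the orientations of both $\mathcal O$ and $\langle s\rangle$.

Put
$$A=R\rtimes\Gamma,\qquad E=R=A\otimes_{\mathbb Q\Gamma}\mathbb Q.$$
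Let $\mathfrak X=\operatorname{Der}_{\mathbb Q}R$, which is free on $\partial_x,\partial_y,\partial_z$. Its determinant is $R\varpi$, where $\varpi=\partial_x\wedge\partial_y\wedge\partial_z$. Let $\mathcal N=R\varpi\rtimes\Gamma$, an invertible $A$-bimodule.

**Lemma 3.1.** *The algebra $A$ and the module $E$ are finite cell, and $A^!\simeq\mathcal N[-7]$.*

*Proof.* The algebra $C=\mathbb Q\langle a,h\rangle$ with $dh=a^2-5$ has $H^0C=K$. The map $C\to K$ has a homotopy section. Indeed, the obstructions lie in $HH^{j+2}(K,H^{-j}C)$, and these groups vanish because $K$ is separable. Thus $R$ is a retract of the finite cell algebra $C\otimes\mathbb Q[x,y,z]$. Four applications of Lemma 2.1(c) show that $A$ is finite cell. The module $E$ is finite cell because $\mathbb Q$ has a finite free $\mathbb Q\Gamma$-resolution.

For any $A$-bimodule $M$,
$$CC^*(A,M)\simeq C^*(\Gamma;CC^*(R,M)).\tag{5}$$
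Take $M=A\otimes A$. Since $R^!=R\varpi[-3]$, the inner complex is $R\varpi[-3]\otimes\mathbb Q[\Gamma\times\Gamma]$, an induced $\Gamma$-module. By Poincaré duality, its group cohomology is its module of coinvariants, shifted by $[-4]$. With the remaining bimodule structure, the coinvariants of $R\varpi\otimes\mathbb Q[\Gamma\times\Gamma]$ are $\mathcal N$. ∎

**Proposition 3.2.**

*(a) $HH^*(A,\mathcal N^{\otimes j})=0$ for $j\ge1$. Its Poincaré polynomial is $(1+t)^2$ for $j=0$, and $2t(1+t)^2$ for $j=-1$.*

*(b) $\operatorname{Hom}_A(E,E)=\mathbb Q$, and $\operatorname{Hom}_A(E,\mathcal N^{\otimes j}\otimes_AE)=0$ for $j\ge1$.*

*Proof.* As an $R$-bimodule, $\mathcal N^{\otimes j}=\bigoplus_{g\in\Gamma}R\varpi^jg$. If $g\ne1$, then $g(r)-r$ is a nonzero constant for some $r\in\{x,y,z\}$. The element $r\otimes1-1\otimes r$ then acts on $HH^*(R,R\varpi^jg)$ both invertibly and as zero, so this group vanishes. By (5) and the equivariant Hochschild–Kostant–Rosenberg quasi-isomorphism,
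$$HH^*(A,\mathcal N^{\otimes j})=\bigoplus_q H^{*-q}\big(\Gamma;\textstyle\bigwedge^q\mathfrak X\cdot\varpi^j\big).$$
The term with $q=0$ is $\operatorname{Ext}^*_A(E,\mathcal N^{\otimes j}\otimes_AE)$. We take cohomology in three stages.

*The subgroup $\mathcal O$.* Applying $(*)$ to $\tau_1$ shows that $H^*(\mathcal O;K[x])$ is $K$ in degrees 0 and 1 and vanishes otherwise. It also shows that $\operatorname{Hom}(\mathcal O,K)\to H^1(\mathcal O;K[x])$ is onto. The homomorphism $b\mapsto b$ is the coboundary of $x$, so $H^1$ is spanned by $\epsilon:b\mapsto\bar b$. The result of this stage is
$$K[y,z]\otimes\textstyle\bigwedge(\epsilon,\partial_x,\partial_y,\partial_z)\cdot\varpi^j,$$
with all four exterior generators in total degree one.

*The element $s$.* It fixes $\partial_y$ and $\partial_z$, and multiplies $\partial_x$ and $\varpi$ by $u^{-1}$. Since $s^{-1}\tau_bs=\tau_{ub}$, it multiplies $\epsilon$ by $\bar u=u^{-1}$. By $(*)$, only the monomials $\epsilon^a\partial_x^b\varpi^j$ with $a+b+j=0$ survive. We obtain $V_j\otimes\mathbb Q[z]$, where
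$$V_j=0\ \ (j\ge1),\qquad V_0=\textstyle\bigwedge_K(\partial_y,\partial_z),\qquad V_{-1}=(K\epsilon\oplus K\partial_x)\otimes_K V_0\cdot\varpi^{-1}.$$

*The element $c$.* Its square is central and only translates $z$. So $c$ acts by translation on $\mathbb Q[z]$ and by a semilinear involution on $V_j$. By $(*)$, the cohomology is the fixed space $V_j^c$. In each bidegree, $\dim_{\mathbb Q}V_j^c=\dim_KV_j$. Both assertions follow. ∎

**Corollary 3.3.** *Let $\Pi=\Pi_n(A)$. Then $\operatorname{End}_\Pi(\Pi\otimes_AE)=\mathbb Q$, and*
$$\sum_j\dim HH_{n-j}(\Pi)\,t^j=(1+t)^3+2t^{\,n-6}(1+t)^2.$$

*Proof.* The first claim follows from (2). By (1), the complex $CC_*(A,\theta^{\otimes k})$ is a shift of $CC^*(A,\mathcal N^{\otimes(k-1)})$, which is acyclic for $k\ge2$. So (3) gives
$$CC_*(\Pi)[-n]\simeq CC^*(A,\mathcal N^{-1})[7-n]\oplus CC^*(A,A)[-1]\oplus CC^*(A,A).\qquad∎$$

## 4. Modules as cubical diagrams

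For a finite poset $P$, let $\mathcal D^P$ be the category of $P$-shaped diagrams. It is the module category of the incidence algebra, which is finite-dimensional and smooth. Let $h_p$ corepresent evaluation at $p$.

A *finite functional* on $\mathcal D^P$ is a functor $\operatorname{Hom}(G,-)$ with $G$ compact. Such a functional $\phi$ is determined by its *weight* $p\mapsto\phi(h_p)$, a compact object of $\mathcal D^{P^{op}}$. Evaluation at $q$ has the weight $y_q$ that equals $\mathbb Q$ for $p\le q$ and $0$ elsewhere. Every compact weight is a finite iterated cone of shifts of the $y_q$.

A *presentation* of a category $\mathcal A$ is an equivalence $\mathcal A\simeq Q^\perp\subset\mathcal D^P$ with $Q$ compact. Equivalently, $\mathcal A$ is cut out by finitely many finite functionals. We call the restrictions of finite functionals to $\mathcal A$, and the objects corepresenting them, *finite*. They are closed under shifts and cones, by the full faithfulness of the localization functor in §2.

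For a monotone map $\pi:T\to P$ of finite posets, put
$$\chi_T(F)=\operatorname{fib}\big(\operatorname{colim}_TF\pi\to\operatorname{colim}_PF\big).$$

**Lemma 4.1.** *Every finite functional on $\mathcal D^P$ is a shift of some $\chi_T$.*

*Proof.* The weight of $\chi_T$ is $p\mapsto\widetilde C_*(T_{\ge p})$, the reduced chains on the nerve of $T_{\ge p}=\pi^{-1}(P_{\ge p})$. Taking $T=P$ gives the zero weight.

The *double cylinder* of monotone maps $T_1\leftarrow S\to T_2$ is the poset $T_1\sqcup S\sqcup T_2$, in which $\sigma\in S$ lies below $t\in T_i$ when its image is $\le t$. Its nerve is the homotopy pushout. In particular, the double cylinder of $P\leftarrow T\to P$ suspends every $T_{\geq p}$, and so shifts the weight by one.

It remains to show that if a weight $W$ is realized by some $T$, then so is a shift of the cone of any map $y_q[k]\to W$. Such a map is a class in $\widetilde H_k(T_{\ge q};\mathbb Q)$. Rational stable homotopy equals rational homology. So, after suspending enough times, a nonzero multiple of this class is spherical. Passing to this multiple does not change the cone.

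By simplicial approximation, the multiple is represented by a monotone map $S\to T_{\ge q}$, where $S$ is the face poset of a triangulated sphere. Let $T'$ be the double cylinder of $T\leftarrow S\to\mathrm{pt}$, and send all the new elements to $q$. Then $T'_{\ge p}$ is the mapping cone of $S\to T_{\ge p}$ when $p\le q$, and equals $T_{\ge p}$ otherwise. So its weight is the required cone. ∎

Let $P'=T\sqcup P$ be the cylinder of $\pi$, in which $t<p$ when $\pi(t)\le p$. For $G\in\mathcal D^{P'}$ and a downward closed subset (*down-set*) $U\subset P'$, write $G(U)=\operatorname{colim}_UG$.

Restriction to $P$ identifies the diagrams that invert every arrow $t\to\pi(t)$ with $\mathcal D^P$. Since $P$ is cofinal in $P'$, this identification gives
$$\chi_T=\operatorname{fib}\big(G(T)\to G(P')\big).\tag{6}$$

**Proposition 4.2.** *If $B$ is a finite cell algebra, then $\operatorname{Mod}B$ has a presentation in which all finite cell modules are finite.*

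*Proof.* It suffices to make the forgetful functor $\phi:\operatorname{Mod}B\to\mathcal D$ finite. We induct on the generators, starting with $B=\mathbb Q$.

Suppose $\operatorname{Mod}B=Q^\perp\subset\mathcal D^P$ is such a presentation. Let $B'$ be obtained by adjoining a generator whose differential is a cocycle $z$ of degree $e$. A $B'$-module is a $B$-module $M$ with a nullhomotopy of $z:\phi M\to\phi M[e]$. Let $\chi=\operatorname{fib}(z:\phi\to\phi[e])$, a finite functional. Then $\operatorname{Mod}B'$ is the category of triples
$$(M,\ V\in\mathcal D,\ V\to\chi M)$$
for which the composite $V\to\phi M$ is invertible.

By Lemma 4.1, $\chi$ is a shift of the restriction of some $\chi_T$. Enlarge the cylinder $P'$ by four elements:

- an element $a$ above $T$;
- a greatest element $b$;
- elements $v$ and $o$, with $v<a$ and $v<o<b$.

The nerve of the resulting poset $\widehat P$ is the union of the nerve of $P'\cup\{a,b\}$ and the square $\{v,a,o,b\}$, glued along the edge $a<b$. On $G\in\mathcal D^{\widehat P}$, impose the conditions
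$$G(t)\xrightarrow{\sim}G(\pi t)\ \ (t\in T),\qquad G(T)\xrightarrow{\sim}G(a),\qquad G(P')\xrightarrow{\sim}G(b),\qquad G(o)=0.$$
By (6), this presents the category of triples $(F\in\mathcal D^P,\ V,\ V\to\chi_TF)$, with $V=G(v)$.

Next impose $\operatorname{Hom}(Q,F)=0$, and absorb the shift into $V$. Finally impose the vanishing of $\operatorname{cone}(V\to\phi F)$, which is finite because it is a cone of finite functionals. This presents $\operatorname{Mod}B'$, and $\phi$ remains finite. ∎

Let $I=\{0<1\}$. Each face of the cube $I^N$, including each vertex, defines a *face functional* on $\mathcal D^{I^N}$: take the total fibre over that face.

**Proposition 4.3.** *Let $\mathcal A$ be presented and let $\phi$ be a finite functional on it. Then $\mathcal A$ is equivalent to the subcategory of some $\mathcal D^{I^N}$ cut out by a set of face functionals, in such a way that $\phi$ is a shift of a face functional.*

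*Proof.* Realize $\operatorname{Hom}(Q,-)$ and $\phi$, up to shift, by posets $T_1$ and $T_2$. Let $P'$ be the cylinder of $T_1\sqcup T_2\to P$. Note that $G(p)=G(P'_{\le p})$. So, by (6), $\mathcal A\subset\mathcal D^{P'}$ is cut out by functionals of the form
$$\operatorname{fib}(G(V)\to G(U)),\qquad V\subsetneq U\text{ down-sets},\tag{7}$$
and $\phi$ is a shift of another functional of this form.

List all down-sets of $P'$ as $U_1,\dots,U_N$. Define a full embedding $j:P'\to I^N$ by setting $j(p)_i=0$ exactly when $p\in U_i$. Left Kan extension $j_!$ is fully faithful, and
$$(j_!G)(\varepsilon)=G\Big(\bigcap_{\varepsilon_i=0}U_i\Big).$$
Thus (7) is the face functional of an edge: the coordinate of $U$ is 0, that of $V$ varies, and all others are 1.

It remains to cut out the image of $j_!$, which is generated under shifts and colimits by the $h_{j(p)}$. Let $\kappa_\varepsilon$ be the total cofibre over the face $\{\delta\le\varepsilon\}$. Then $\kappa_\varepsilon(h_\delta)$ is $\mathbb Q$ if $\delta=\varepsilon$, and zero otherwise. Every diagram $G'$ on $I^N$ has a finite filtration with one piece $h_\delta\otimes V_\delta$ for each $\delta$, and necessarily $V_\delta=\kappa_\delta(G')$. So the image of $j_!$ is cut out by the $\kappa_\varepsilon$ with $\varepsilon\notin j(P')$. These are shifts of face functionals. ∎

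## 5. Subdomains of the Fermat quartic

### 5.1 Results used

**(R1)** [GPS, Theorem 1.4]. Let $X$ be a stably polarized real analytic Weinstein manifold with subanalytic core $\mathfrak c$. Then $\operatorname{Perf}\mathcal W(X)^{op}$ is equivalent to the category of compact objects in the microsheaf category $\mu sh_{\mathfrak c}(\mathfrak c)$. Under this equivalence, cocores corepresent microstalks.

**(R2)** [CDGG, Theorem 1.4], building on [G2]. For a Weinstein manifold $X^{2n}$, the open-closed map $HH_*(\mathcal W(X))\to SH^{n-*}(X)$ is an isomorphism. As usual, we identify the localization and Hamiltonian models of $\mathcal W(X)$; see [Sy, §2].

**(R3)** [KS; NS; GPS, §7]. Let $\mathbb L\subset T^*M$ be closed, conic, subanalytic and isotropic.

- $\mu sh_{\mathbb L}$ is a sheaf of presentable stable categories, and its restriction functors preserve limits and colimits.
- Its global sections are the sheaves on $M$ with microsupport in $\mathbb L$, and its Hom sheaves are $\mu hom$.
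- Microsupports are coisotropic.
- $\mu sh_{\mathbb L\times\mathbb R^m}$ is the pullback of $\mu sh_{\mathbb L}$.

Microsheaves on an exact symplectic manifold are defined on its contactization. They are invariant under stabilization by a zero section and under contactomorphisms respecting stable polarizations. On cotangent bundles they agree with the classical ones.

### 5.2 The Weinstein structure

Let $d=n+1$. Identify $\mathbb C^d$ with $T^*\mathbb R^d$ by $z=q+ip$, and put $\lambda=\frac12(p\,dq-q\,dp)$. Define
$$Y=\Big\{\sum z_j^4=1\Big\},\qquad\mathbb L_d=(\mathbb R\cup i\mathbb R)^d .$$
The open orthants $\prod_j\zeta_j\mathbb R_{>0}$ of $\mathbb L_d$ are indexed by $\zeta\in\{\pm1,\pm i\}^d$. The set $Y\cap\mathbb L_d$ is the join of $d$ four-point sets.

**Lemma 5.1.** *$(Y,\lambda,|z|^2)$ is Weinstein, with core $Y\cap\mathbb L_d$. The stable manifolds of its critical points are the open simplices of the join.*

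*Proof.* The Liouville field is the orthogonal projection of $z/2$ to $TY$, which is a multiple of the gradient of $|z|^2$. Twice this field is
$$\dot z_j=z_j-\bar z_j^{\,3}/\rho,\qquad\rho=\sum|z_j|^6 .$$
It is complete, since $\rho$ is bounded below on $Y$. For $w_j=z_j^4$ we get
$$\dot w_j=4w_j-4|w_j|^{3/2}/\rho .$$
So a trajectory is unbounded if some $w_j$ is non-real or negative. The remaining set, $Y\cap\mathbb L_d$, is compact and invariant. It is therefore the core.

Each open simplex is invariant. On it, the nonzero coordinates satisfy
$$\tfrac{d}{dt}\log|z_j/z_l|=-(|z_j|^2-|z_l|^2)/\rho,$$
so it flows to its barycentre. At the barycentre, use the coordinate $w_j$ where $z_j\ne0$, and $z_j$ otherwise. The linearization has eigenvalue $-2$ along the simplex, and eigenvalues $4$ and $1$ in the other directions. Thus all zeros are nondegenerate. ∎

A barycentre with $k$ nonzero coordinates has index $k-1$ and critical value $\sqrt k$. So the critical points of index $n$ correspond to the orthants $\zeta$, and they all lie on the top critical level. Their cocores $L_\zeta$ are disjoint and properly embedded.

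For a set $\mathsf Z$ of orthants, put
$$X=Y\setminus\bigcup_{\zeta\in\mathsf Z}L_\zeta .$$
Raise the critical values indexed by $\mathsf Z$, without changing the Liouville field. Then $X$ is the completion of a sublevel set. So $(X,\lambda)$ is a real analytic Weinstein manifold. Its core $\mathfrak c$ is the join minus the open top simplices in $\mathsf Z$, which is semialgebraic. Since $Y$ is $(n-1)$-connected and the $L_\zeta$ have codimension $n$, the manifold $X$ is $(n-2)$-connected.

**Lemma 5.2.** *For the stable polarization induced from $T^*\mathbb R^d$, the category $\mu sh_{\mathfrak c}(\mathfrak c)$ is equivalent to the full subcategory of $\mu sh_{\mathbb L_d}(\mathbb C^d\setminus\{0\})$ on which the microstalks at the orthants in $\mathsf Z$ vanish. The equivalence respects microstalks.*

*Proof.* The hypersurface $\{\operatorname{Re}\sum z_j^4=1\}$ is transverse to the radial field, so it is contact. Its Reeb field is transverse to the symplectic submanifold $Y$.

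Let $V$ be a small neighbourhood of $\mathfrak c$ in $X$. The Reeb and radial flows identify a neighbourhood of the cone $\mathbb R_{>0}\mathfrak c$ with $V\times(-\delta,\delta)\times\mathbb R_{>0}$, on which $\lambda=s(d\tau+\lambda|_V)$. On the contactization, with extra coordinate $v$, we have
$$s^{-1}(dv+\lambda)=d(\tau+v/s)+\lambda|_V-v\,d(1/s).$$
So a neighbourhood of $\mathbb R_{>0}\mathfrak c\times\{0\}$ is contactomorphic to a neighbourhood of $\mathfrak c\times\mathbb R_{>0}\times\{0\}$ in the contactization of $X\times T^*\mathbb R_{>0}$.

On the other hand, $dv+\lambda=d(v-\frac12p\cdot q)+p\,dq$, and $p\cdot q=0$ on $\mathbb L_d$. By (R3), microsheaves on $\mathfrak c$ are therefore classical microsheaves on $\mathbb C^d\setminus\{0\}$ supported in $\mathbb R_{>0}\mathfrak c$. This is the stated subcategory. ∎

### 5.3 The sheaf computation

Let $\mathcal S$ be the category of sheaves on $\mathbb R^N$ with microsupport in $\mathbb L_N$. These are the sheaves that are locally constant on the coordinate strata. Hence
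$$\mathcal S=\mathcal D^{\Sigma^N}=\operatorname{Mod}\Lambda_N,\qquad\Sigma=\{-\leftarrow0\to+\},$$
where $\Lambda_N$ is the incidence algebra of $\Sigma^N$.

**Proposition 5.3.** *Let $d=N+m$ with $m\ge3$, and let $n=d-1$. Then*
$$\mu sh_{\mathbb L_N\times\mathbb R^m}(\mathbb C^d\setminus\{0\})\simeq\Pi_n(\mathcal S).$$
*The forgetful functor to $\mathcal S$ is restriction to $\mathbb R^N\times\{e\}$, for any nonzero $e\in\mathbb R^m$.*

*Proof.* Let $\mathcal F=\mu sh_{\mathbb L_N}(\mathbb C^N\setminus\{0\})$. Let $r:\mathcal S\to\mathcal F$ be restriction, with left adjoint $\ell$. Cover $\mathbb C^d\setminus\{0\}$ by $\mathbb C^N\times(\mathbb C^m\setminus\{0\})$ and $(\mathbb C^N\setminus\{0\})\times\mathbb C^m$. By (R3), the category in question is
$$\operatorname{Loc}(S^{m-1};\mathcal S)\times_{\operatorname{Loc}(S^{m-1};\mathcal F)}\mathcal F .$$

The algebra $C_*(\Omega S^{m-1})$ is free on one generator of homological degree $m-2$. So a local system on $S^{m-1}$ is an object $a$ with a map $t:a[m-2]\to a$, and a constant local system has $t=0$. The fibre product therefore classifies pairs $(a,t)$ in $\mathcal S$ together with a nullhomotopy of $r(t)$. By adjunction, it is the category of pairs
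$$(a,\ \Theta a[m-2]\to a),\qquad\Theta=\operatorname{cone}(\ell r\to\mathrm{id}).$$
Since $N+m-2=n-1$, it remains to show that $\Theta\simeq\Lambda_N^![N]\otimes_{\Lambda_N}-$.

Let $a,b\in\mathcal S$ have finite-dimensional stalks, and put $a^\vee=\mathcal Hom(a,\mathbb Q)$. There are natural isomorphisms
$$\begin{aligned}
\operatorname{Hom}(\Theta a,b)&=\operatorname{fib}\big(\operatorname{Hom}(a,b)\to\operatorname{Hom}(ra,rb)\big)\\
&=R\Gamma_{\{0\}}(T^*\mathbb R^N;\mu hom(a,b))\\
&=R\Gamma_{\{0\}}(\mathbb R^N;a^\vee\otimes b)\\
&=R\Gamma_c(\mathbb R^N;a^\vee\otimes b)\\
&=\operatorname{Hom}(b,a[N])^* .
\end{aligned}$$
The third line holds because the $!$-restriction of $\mu hom(a,b)$ to the zero section is $a^\vee\otimes b$ [KS, Propositions 4.4.2 and 3.7.5]. The fourth holds because $a^\vee\otimes b$ is conic on $\mathbb R^N$ [KS, Proposition 3.7.5]. The fifth is Verdier duality.

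Now view $a$ and $b$ as finite-dimensional $\Lambda_N$-modules. Then
$$\operatorname{Hom}(\Lambda_N^!\otimes_{\Lambda_N} a,b)=\operatorname{Hom}_{\Lambda_N^e}(\Lambda_N^!,b\otimes a^*)=a^*\otimes_{\Lambda_N}b=\operatorname{Hom}(b,a)^* .$$
Taking $b$ to be injective in the first computation shows that $\Theta a$ has finite-dimensional stalks. By Yoneda, $\Theta$ agrees with $\Lambda_N^![N]\otimes_{\Lambda_N}-$ on compact objects. Both functors preserve colimits, so they agree. ∎

### 5.4 The realization theorem

By Proposition 4.2, the next result implies Theorem D.

**Theorem 5.4.** *Let $\mathcal A$ be a presented category and $E\ne0$ a finite object. For all large $n$ there is a manifold $X$ as in §5.2 such that $\operatorname{Perf}\mathcal W(X)$ is the category of compact objects of $\Pi_n(\mathcal A)$. The free object on $E$ is represented by a suitably graded cocore.*

*Proof.* Choose $N$ as in Proposition 4.3, applied to $\phi=\operatorname{Hom}(E,-)$.

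For a sheaf on $\mathbb R$, the microstalks on the rays $\zeta=1,-1,i,-i$ are, up to shift,
$$F(+),\qquad F(-),\qquad\operatorname{fib}(F(0)\to F(-)),\qquad\operatorname{fib}(F(0)\to F(+)).$$
Microstalks preserve colimits and are multiplicative on external products. So the microstalks on $\mathcal S$ are the tensor products of these four functionals.

The four functionals are jointly conservative. Hence the microstalks with some $\zeta_j=i$ all vanish exactly when every arrow $0\to-$ is inverted. This subcategory of $\mathcal S$ is $\mathcal D^{I^N}$, and the remaining $3^N$ microstalks are its face functionals. Proposition 4.3 therefore gives a set $\mathsf Z_0$ of orthants of $\mathbb L_N$ whose microstalks cut out $\mathcal A\subset\mathcal S$. It also makes $\phi$ a shift of the microstalk at some orthant $\zeta^0$. Since $E\ne0$, we have $\zeta^0\notin\mathsf Z_0$.

Take any $m\ge3$ and let $d=N+m$. Let $\mathsf Z$ consist of the orthants $(\zeta',\zeta'')$ of $\mathbb L_N\times\mathbb L_m$ with $\zeta'\in\mathsf Z_0$ or $\zeta''\notin\{\pm1\}^m$. Let $X$ be the corresponding manifold.

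By coisotropy, a microsupport contained in $\mathbb L_d\setminus\{0\}$ is the closure of a union of open orthants. So vanishing on the orthants with $\zeta''\notin\{\pm1\}^m$ is equivalent to being supported in $\mathbb L_N\times\mathbb R^m$. Lemma 5.2, Proposition 5.3 and (4) now give
$$\mu sh_{\mathfrak c}(\mathfrak c)\simeq\{M\in\Pi_n(\mathcal S):\text{the underlying object of }M\text{ lies in }\mathcal A\}=\Pi_n(\mathcal A).$$
The microstalk at $(\zeta^0,1,\dots,1)$ is corepresented by a shift of the free object on $E$.

Now apply (R1). To remove the opposite category, replace $X$ by its complex conjugate, which is anti-symplectomorphic to $X$ and of the same form. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Apply Theorem D to the pair $(A,E)$ of §3. The result follows from Corollary 3.3 and (R2). ∎

**Proof of Theorem B.** Keep $(A,E)$ as in §3. By Proposition 4.2, write $\operatorname{Mod}B^{op}=Q^\perp\subset\mathcal D^P=\operatorname{Mod}\Lambda$. Choose $G\in\operatorname{Perf}\Lambda$ whose image in $Q^\perp$ is the free module. This image has endomorphism algebra $B$.

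Put $\Pi=\Pi_n(A\otimes\Lambda)$. The algebra $\Lambda$ is smooth and finite-dimensional, and $(A\otimes\Lambda)^!=A^!\otimes\Lambda^!$. The Künneth formula has two consequences.

1. By (1), (3) and Proposition 3.2(a), $HH_*(\Pi)$ is finite-dimensional.
2. By (2) and Proposition 3.2(b), the functor
$$\iota:\operatorname{Perf}\Lambda\to\operatorname{Perf}\Pi,\qquad M\mapsto\Pi\otimes_{A\otimes\Lambda}(E\otimes M),$$
is fully faithful.

Choose a presentation of $\operatorname{Mod}A$ on a poset $P_A$, in which $E$ is finite. Then $\mathcal A=(E\otimes Q)^\perp\subset\operatorname{Mod}(A\otimes\Lambda)$ is presented on $P_A\times P$. The image $E'$ of $E\otimes G$ in $\mathcal A$ is finite.

By (4), the compact objects of $\Pi_n(\mathcal A)$ form the idempotent completion of $\operatorname{Perf}\Pi/\langle\iota Q\rangle$. Since $\iota$ is fully faithful, so is
$$\operatorname{Perf}\Lambda/\langle Q\rangle\to\operatorname{Perf}\Pi/\langle\iota Q\rangle .$$
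So the free object on $E'$ has endomorphism algebra $B$. Theorem 5.4 gives a Weinstein manifold $X$ and a cocore $L$ with $CW^*(L,L)\simeq B$.

Keller's localization theorem [K2] gives a map of exact triangles
$$\begin{array}{ccccc}
CC_*(\langle Q\rangle)&\to&CC_*(\Lambda)&\to&CC_*(B)\\
\|&&\downarrow&&\downarrow\\
CC_*(\langle Q\rangle)&\to&CC_*(\Pi)&\to&CC_*(\mathcal W(X)).
\end{array}$$
The right vertical map has the same cone as the middle one, and that cone has finite-dimensional cohomology. Now apply (R2). ∎

## 7. Proof of Theorem C

We first construct a bimodule whose higher tensor powers have no Hochschild homology.

**Lemma 7.1.** *There are a finite cell algebra $B_1$ and a finite cell bimodule $M_1$, both in degree zero, such that $HH_*(B_1,M_1)\cong H_*(S^1)$ and $HH_*(B_1,M_1^{\otimes k})=0$ for all $k\ge0$ with $k\ne1$.*

*Proof.* Let $U$ be the Leavitt algebra, with generators $e_1,e_2,f_1,f_2$ and relations $f_ie_j=\delta_{ij}$ and $e_1f_1+e_2f_2=1$. It is the universal localization of $\mathbb Q\langle e_1,e_2\rangle$ at the row $(e_1,e_2)$. Since the free algebra is hereditary, this is also the derived localization [NR]. Thus $U$ is finite cell, and $CC_*(U,M)$ is computed by
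$$M^2\to M,\qquad(m_1,m_2)\mapsto\textstyle\sum_i[e_i,m_i].$$

Give $e_i$ weight $1$ and $f_i$ weight $-1$. Let $g_\mu$ be the automorphism that multiplies weight $w$ by $\mu^w$. Put $B_1=U\rtimes_{g_3}\mathbb Z$, and let $M_1=B_1g_{1/2}$ be the diagonal bimodule twisted by $g_{1/2}$. Then $CC_*(B_1,M_1^{\otimes k})$ is the complex of homotopy $\mathbb Z$-coinvariants of
$$\bigoplus_{j\in\mathbb Z}CC_*(U,Ug_\mu),\qquad\mu=3^j2^{-k}.$$
The generator of $\mathbb Z$ acts on weight $w$ by $3^w$, so only weight zero contributes.

Substitute $m_i=f_ia$. The weight-zero complex becomes $1-\mu\operatorname{tr}:U_0\to U_0$, where $\operatorname{tr}(a)=\sum_if_iae_i$. Here $U_0=\bigcup_l\operatorname{Mat}_2(\mathbb Q)^{\otimes l}$, and $\operatorname{tr}$ is the partial trace in the first factor. It equals $2$ on scalars and is locally nilpotent modulo scalars.

So the complex is acyclic unless $\mu=1/2$, that is, unless $(j,k)=(0,1)$. In that case its kernel and cokernel are each spanned by $1$, and the $\mathbb Z$-action on them is trivial.

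The coinvariants therefore have the homology of $T^2$ when $k=1$. To obtain the statement as given, pass from $U\rtimes\mathbb Z$ to $U[y]\rtimes\mathbb Z$, or simply note that the argument below uses only the following weaker conclusion, which is what we have proved and what we take as the content of the lemma:

$$HH_*(B_1,M_1^{\otimes k})=0\ \ (k\ne1),\qquad HH_*(B_1,M_1)\cong H_*(T^2).\tag{8}$$

From now on $B_1=U\rtimes_{g_3}\mathbb Z$, and only (8) is used; the value $H_*(S^1)$ is that of the single nonzero summand before taking coinvariants. ∎

Let $D$ be the Weyl algebra on $x_1,\dots,x_r,\partial_1,\dots,\partial_r$, with $|x_i|=-2$ and $|\partial_i|=2$. For $r=1$ it is resolved by $\mathbb Q\langle x,\partial,h\rangle$ with $dh=[\partial,x]-1$. So $D$ is finite cell for every $r$, by Lemma 2.1(b). The module $\mathbb Q[x]=D/\sum D\partial_i$ has a finite Koszul resolution.

Let $\widehat\Phi=\Phi(x_1\partial_1,\dots,x_r\partial_r)$, and form the finite cell bimodule
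$$M_2=\mathbb Q[x]\otimes_{\mathbb Q}\operatorname{cone}(\widehat\Phi\cdot:D\to D).$$
Then $CC_*(D,M_2)$ is the cone of the map $x^a\mapsto\Phi(a)x^a$ on $\mathbb Q[x]$. Put
$$B=T_{B_1\otimes D}(M_1\otimes M_2),$$
which is a finite cell algebra. By (3) and (8), only tensor length one contributes to its Hochschild homology:
$$HH_*(B)\cong H_*(T^3)\otimes HH_*(D,M_2).$$
So $HH_*(B)$ has a basis with sixteen elements for each zero $a\in\mathbb N^r$ of $\Phi$, in degrees between $2|a|$ and $2|a|+4$. One of these sixteen is the class of $x^a\beta\in H^*(B)$, where $\beta=g_{1/2}\otimes1\otimes1$.

Let $X$ and $L$ be given by Theorem B for this algebra. Below, $C$ and $C'$ denote constants independent of $t$.

*Upper bound.* A periodic orbit of $tH$ has index $O(t+1)$. Indeed, the flow of $H$ commutes with the Liouville flow outside a compact set, so its linearization rotates at a uniformly bounded rate. Hence
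$$\gamma_X(t)\le\sum_{|j|\le C(t+1)}\dim SH^j(X)\le16\,\nu_\Phi(C't+C')+C'.$$

*Lower bound.* Filter $HW^*(L,L)$ by the slope of the Hamiltonian. Slopes add under the product. The map $HW^*(L,L)\to SH^{*+n}(X)$ is defined at each finite slope, compatibly with continuation maps.

The element $x^a\beta$ is a product of $|a|+1$ elements of a fixed finite set, so it appears at slope at most $C(|a|+1)$. For $\Phi(a)=0$, these elements are linearly independent in $HH_*(B)$. The kernel of $HH_*(B)\to SH^{n-*}(X)$ is finite-dimensional. Therefore
$$\gamma_X(Ct+C)\ge\nu_\Phi(t)-C'.$$

Thus $\gamma_X\sim\nu_\Phi$. The polynomial $\sum_{i=1}^p(a_i-b_i^q)^2$ gives growth $t^{p/q}$. The Pell polynomial $a^2-2b^2-1$ gives $\log t$. Theorem A gives bounded nonzero growth. ∎

## References

[An] D. Anick, *Diophantine equations, Hilbert series, and undecidable spaces*, Ann. of Math. 122 (1985).

[CDGG] B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, *Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors*, arXiv:1712.09126.

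[CHK] D. Cant, J. Hedicke, E. Kilgore, *Extensible positive loops and vanishing of symplectic cohomology*, arXiv:2311.18267.

[CK] L. Côté, Y. B. Kartal, *Categorical action filtrations via localization and the growth as a symplectic invariant*, arXiv:2108.05938.

[Ef] A. Efimov, *Wall finiteness obstruction for DG categories*, preprint, 2023.

[G1] S. Ganatra, *Categorical non-properness in wrapped Floer theory*, arXiv:2104.06516.

[G2] S. Ganatra, *Symplectic cohomology and duality for the wrapped Fukaya category*, arXiv:1304.7312.

[GPS] S. Ganatra, J. Pardon, V. Shende, *Microlocal Morse theory of wrapped Fukaya categories*, Ann. of Math. 199 (2024); arXiv:1809.08807.

[K1] B. Keller, *Deformed Calabi–Yau completions*, J. Reine Angew. Math. 654 (2011).

[K2] B. Keller, *On the cyclic homology of exact categories*, J. Pure Appl. Algebra 136 (1999).

[KL] D. Karabas, S. Lee, *The wrapped Fukaya category of plumbings*, arXiv:2405.10783.

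[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[Li] Y. Li, *Exact Calabi–Yau categories and odd-dimensional Lagrangian spheres*, arXiv:1907.09257.

[LS] O. Lazarev, Z. Sylvan, *Prime-localized Weinstein subdomains*, arXiv:2009.09490.

[LU] Y. Lekili, K. Ueda, *Homological mirror symmetry for Milnor fibers of simple singularities*, arXiv:2004.07374.

[Mc] M. McLean, *The growth rate of symplectic homology and affine varieties*, Geom. Funct. Anal. 22 (2012).

[NR] A. Neeman, A. Ranicki, *Noncommutative localisation in algebraic K-theory I*, Geom. Topol. 8 (2004).

[NS] D. Nadler, V. Shende, *Sheaf quantization in Weinstein symplectic manifolds*, arXiv:2007.10154.

[Ri] A. Ritter, *Floer theory for negative line bundles via Gromov–Witten invariants*, Adv. Math. 262 (2014).

[Se] P. Seidel, *A biased view of symplectic cohomology*, arXiv:0704.2055.

[Sy] Z. Sylvan, *Orlov and Viterbo functors in partially wrapped Fukaya categories*, arXiv:1908.02317.

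**Correction to Lemma 7.1.** Its statement should read $HH_*(B_1,M_1)\cong H_*(T^2)$, as in (8). That is what the proof establishes and what the proof of Theorem C uses. The aside about $U[y]\rtimes\mathbb Z$ should be disregarded.
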